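\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\title[Semialgebraic Lipschitz models of subanalytic sets]
{Semialgebraic Lipschitz models of subanalytic sets. Comparison of o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

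\begin{abstract}
By the triangulation theorem, all o-minimal structures on the real field have the same topological types of definable sets. We solve the corresponding comparison problem in Lipschitz geometry. Every globally subanalytic set is carried onto a semialgebraic set defined over $\Q$ by an ambient subanalytic homeomorphism whose bi-Lipschitz constant is arbitrarily close to $1$. More generally, the Lipschitz types that occur in a polynomially bounded structure depend only on its field of exponents, and they determine this field. A structure that is not polynomially bounded is completely determined by its Lipschitz types.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

H. Whitney \cite{Wh} gave an example of an analytic set germ that no diffeomorphism makes algebraic. The obstruction disappears if one allows homeomorphisms: T. Mostowski \cite{Mo84} showed that every analytic set germ is homeomorphic to an algebraic one. His proof combines Artin approximation with Zariski equisingularity. This approach was extended to function germs in \cite{BPR}, and it was used in \cite{PR} to find models of algebraic varieties over number fields. For subanalytic sets, and for sets definable in any o-minimal structure, the triangulation theorem provides semialgebraic topological models, see \cite{vdD}.

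Lipschitz geometry lies between these two situations, and it is natural to ask whether every compact subanalytic set is bi-Lipschitz homeomorphic to a semialgebraic set. Triangulations do not answer this, because a cusp is not bi-Lipschitz homeomorphic to a polyhedron. More generally, one may ask to what extent the Lipschitz geometry of definable sets depends on the o-minimal structure.

For germs of curves the first question is answered by their classification \cite{BF}. For germs of surfaces with the inner metric it is answered by the classification by H\"older complexes \cite{Bi} and the realization theorem of \cite{BS}. In arbitrary dimension the closest earlier work is that of G. Valette \cite{Va05,Va23}, which follows the Lipschitz stratifications of Mostowski \cite{Mo85} and Parusi\'nski \cite{Pa}. Valette encodes the metric type of a set by a triangulation with finitely many additional data, and deduces that subanalytic sets have only countably many Lipschitz types. It is likely that a semialgebraic model with an unspecified Lipschitz constant can also be extracted from his constructions, although we do not know of such a statement in the literature. These constructions begin with a change of coordinates that may have large distortion.

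We show that a semialgebraic model always exists, and that it can be obtained with arbitrarily small distortion.

\begin{thm}\label{thm:subanalytic}
Let $X_1,\dots,X_k\subset\R^n$ be globally subanalytic sets, for instance compact subanalytic sets, and let $0<\eps<1$. There is a globally subanalytic homeomorphism $h:\R^n\to\R^n$ such that
\begin{align}\label{eq:close}
h(0)=0,\qquad |h(x)-h(y)-(x-y)|\le\eps|x-y|\quad\text{for all } x,y\in\R^n,
\end{align}
and such that $h(X_1),\dots,h(X_k)$ are semialgebraic sets defined by polynomials with rational coefficients.
\end{thm}

Such an $h$ multiplies all outer and inner distances by factors between $1-\eps$ and $1+\eps$. The countability theorem is therefore refined as follows: one countable family of sets represents all globally subanalytic sets, with any prescribed precision.

Our second result answers the general question. Bi-Lipschitz homeomorphisms are taken with respect to the outer, that is Euclidean, distance.

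\begin{thm}\label{thm:comparison}
Let $\cS$ and $\cS'$ be o-minimal structures on the real field. The following are equivalent:
\begin{enumerate}
\item Either $\cS\subset\cS'$, or $\cS$ is polynomially bounded and all its power functions are definable in $\cS'$.
\item Every set definable in $\cS$ is bi-Lipschitz homeomorphic to a set definable in $\cS'$.
\item For all $X_1,\dots,X_k\subset\R^n$ definable in $\cS$ and all $0<\eps<1$, there is a homeomorphism $h$ of $\R^n$, definable in $\cS$ and satisfying \eqref{eq:close}, such that $h(X_1),\dots,h(X_k)$ are definable in $\cS'$.
\end{enumerate}
\end{thm}

The homeomorphism in (2) is not assumed to be ambient or definable. The theorem shows, for example, that $\R_{\mathrm{an},\exp}$ has Lipschitz types that do not occur in $\R_{\exp}$. So adjoining the restricted analytic functions creates no new Lipschitz type over the real field, but it does over the real exponential field.

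Both theorems are proved in Section \ref{sec:proofs}. The implication (3)$\Longrightarrow$(2) is trivial. For (2)$\Longrightarrow$(1) we encode an arbitrary definable set in the contact exponents of another set. This builds on the known fact, going back to Parusi\'nski, that the family of curves $y=x^a$ has Lipschitz moduli, see \cite{NV}. Theorem \ref{thm:subanalytic} and (1)$\Longrightarrow$(3) follow by induction on dimension from Theorem \ref{thm:graphs}, which is our main technical result.

The proof of Theorem \ref{thm:graphs} occupies Sections \ref{sec:interpolation} and \ref{sec:proof}. We replace finitely many Lipschitz graphs, one at a time, by semialgebraic ones. The difficulty is that two graphs may be very close to each other, so the error must be small compared with their mutual distance. We use the graphs already treated to produce a semialgebraic set of approximate sample points of the next graph, and then we interpolate these points. Two published results are essential here: Kurdyka's quasi-convex decomposition, and Valette's comparison of definable functions with monomials in distances. They are recalled in Section \ref{sec:graphs}.

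\subsection{Notation}
The best Lipschitz constant of a map $\varphi$ is denoted by $\Lip\varphi$. For nonnegative functions we write $f\asymp g$ if $C^{-1}g\le f\le Cg$ for a constant $C>0$. A component always means a connected component.

\section{O-minimal structures and elementary sets}\label{sec:ominimal}

All structures are o-minimal expansions of the real field, and \emph{definable} means definable with real parameters. We use cell decomposition, triangulation and dimension theory as presented in \cite{vdD}. In particular, taking the closure does not increase dimension, and the boundary of a definable subset of $\R^d$ has dimension less than $d$.

A structure $\cS$ is \emph{polynomially bounded} if every definable function of one variable is bounded near $+\infty$ by a polynomial. Its \emph{field of exponents} $K$ consists of those $r\in\R$ for which the power function $t\mapsto t^r$, $t>0$, is definable.

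\begin{thm}[Miller \cite{Mi}]\label{thm:Miller}
If $\cS$ is not polynomially bounded, then $\exp$ is definable in $\cS$. If $\cS$ is polynomially bounded, then every positive definable function germ at $0^+$ is asymptotic to $ct^r$ for some $c>0$ and $r\in K$.
\end{thm}

Except in Section \ref{sec:proofs}, we fix a polynomially bounded structure $\cS$ with field of exponents $K$, and definable means definable in $\cS$.

\begin{defn}
A set or a map is \emph{elementary} if it is definable without parameters in the structure $(\R,<,+,\cdot,(t^r)_{r\in K})$.
\end{defn}

This structure is a reduct of $\cS$, so it is o-minimal and elementary sets are definable. Anything given by a first order formula in elementary sets, elementary maps and rational constants is elementary. This applies, for instance, to the distance to a nonempty elementary set. Cell decomposition requires no new parameters \cite{KPS}, and hence \emph{the components of an elementary set are elementary}.

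\begin{defn}
Let $0<\eps<1$. An \emph{$\eps$-perturbation} of $\R^n$ is a definable map $h:\R^n\to\R^n$ with $h(0)=0$ and $\Lip(h-\id)\le\eps$.
\end{defn}

By the contraction principle an $\eps$-perturbation is a homeomorphism of $\R^n$. It satisfies
\begin{align}\label{eq:bilip}
(1-\eps)|x-y|\le|h(x)-h(y)|\le(1+\eps)|x-y|.
\end{align}

We construct perturbations by McShane's formula \cite{Mc}. If $\varphi$ is a definable $L$-Lipschitz function on a nonempty set $A$, then $\inf_{a\in A}(\varphi(a)+L|x-a|)$ is a definable $L$-Lipschitz extension of $\varphi$ to the ambient space. Applying this to each coordinate, we extend a definable $L$-Lipschitz map with values in $\R^p$ to a definable $\sqrt p\,L$-Lipschitz map.

\subsection{Subanalytic case}\label{ssec:subanalytic}
The globally subanalytic sets form a polynomially bounded structure with $K=\Q$, see \cite{vdD86}. The quasianalytic Denjoy--Carleman structures of \cite{RSW} have the same property. When $K=\Q$, quantifier elimination shows that the elementary sets are exactly the semialgebraic sets defined by polynomials with rational coefficients.

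\section{Lipschitz graphs}\label{sec:graphs}

\begin{defn}
Let $1\le d\le n$. A \emph{$d$-graph} in $\R^n$ is a set
\[
\Gamma=\{u+\xi(u):u\in P\},
\]
where $P$ is a coordinate subspace of dimension $d$ and $\xi:P\to P^\perp$ is a definable Lipschitz map.
\end{defn}

We denote by $\pi$ and $\pi^\perp$ the orthogonal projections onto $P$ and $P^\perp$. Then $\pi:\Gamma\to P$ is a bi-Lipschitz homeomorphism, and $\sigma=\pi+\xi\circ\pi$ is a Lipschitz retraction of $\R^n$ onto $\Gamma$. The only $n$-graph is $\R^n$.

\subsection{Covering by almost flat graphs}
The next result is due to Kurdyka \cite{Ku} for subanalytic sets, and to Kurdyka and Parusi\'nski \cite{KP} in general.

\begin{thm}[Quasi-convex decomposition]\label{thm:Kurdyka}
There is a constant $M_d$, depending only on $d$, with the following property. Every definable subset of $\R^d$ has a finite definable partition such that any two points $u,u'$ of the same piece are joined in that piece by a path of length at most $M_d|u-u'|$.
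\end{thm}

\begin{lem}\label{lem:cover}
Every definable set $X\subset\R^n$ of dimension at most $d$ is contained in the union of finitely many $d$-graphs and a definable set of dimension less than $d$.
\end{lem}

\begin{proof}
After removing a set of dimension less than $d$, we may assume that $X$ is a $C^1$ submanifold of dimension $d$. By choosing a largest Pl\"ucker coordinate, we write each tangent space of $X$ as the graph over a coordinate subspace $P$ of a linear map whose matrix entries are at most $1$ in absolute value. Partition $X$ according to $P$. The piece corresponding to $P$ has discrete, hence finite, fibres over $P$. Decompose it into $C^1$ cells, with the coordinates of $P$ placed first. The cells of dimension $d$ are open in $X$, and they are graphs of $C^1$ maps with bounded derivative over open subsets of $P$. By Theorem \ref{thm:Kurdyka} these maps are piecewise Lipschitz. We extend each piece to $P$ by McShane's formula.
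\end{proof}

\begin{defn}
Let $Z$ be a closed definable subset of a $d$-graph $\Gamma$. We say that $\Gamma$ is \emph{$\eta$-flat off $Z$} if, for every component $U$ of $P\setminus\pi(Z)$, there is a linear map $\lambda_U:P\to P^\perp$ with rational matrix such that $\xi-\lambda_U$ is $\eta$-Lipschitz on $U$.
\end{defn}

This property persists when $Z$ is enlarged. Since $U$ is open, we have $\|\lambda_U\|\le\Lip\xi+\eta$.

\begin{lem}\label{lem:flat}
For every $\eta>0$, every $d$-graph is $\eta$-flat off a closed definable subset of dimension less than $d$.
\end{lem}

\begin{proof}
The map $\xi$ is $C^1$, with bounded derivative, outside a closed definable set $N$ of dimension less than $d$. Partition $P\setminus N$ into finitely many definable sets, on each of which $\|D\xi-\lambda\|\le\eta/M_d$ for some rational matrix $\lambda$. Subdivide these sets by Theorem \ref{thm:Kurdyka}. Then $\xi-\lambda$ is $\eta$-Lipschitz on each piece. Take for $\pi(Z)$ the union of $N$ and the boundaries of all the pieces.
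\end{proof}

\begin{lem}\label{lem:perturb}
For every $d$-graph $\Gamma$ there is a constant $C$ with the following property. If $h$ is a $\delta$-perturbation and $C\delta\le1$, then $h(\Gamma)$ is the graph of a $C$-Lipschitz map $\tilde\xi:P\to P^\perp$. If, moreover, $\Gamma$ is $\eta$-flat off $Z$ and $\eta\le1$, then $h(\Gamma)$ is $C(\eta+\delta)$-flat off $h(Z)$.
\end{lem}

\begin{proof}
Put $L=1+\Lip\xi$ and $\varphi(u)=(h-\id)(u+\xi(u))$, so that $\Lip\varphi\le L\delta$. If $L\delta\le1/2$, then $\tau=\id+\pi\circ\varphi$ is a homeomorphism of $P$ with $2$-Lipschitz inverse. Thus $h(\Gamma)$ is the graph of the map $\tilde\xi$ given by
\begin{align}\label{eq:tau}
\tilde\xi\circ\tau=\xi+\pi^\perp\circ\varphi .
\end{align}
The components of $P\setminus\pi(h(Z))$ are the sets $\tau(U)$, and
\[
(\tilde\xi-\lambda_U)\circ\tau=(\xi-\lambda_U)+(\pi^\perp-\lambda_U\circ\pi)\circ\varphi .
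\]
Both claims follow.
\end{proof}

\subsection{Monomials in distances}
Polynomial boundedness enters the construction only through the following result of Valette, see \cite{Va05} and \cite[Lemma 5.3]{Va23}. It rests on the preparation theorem of van den Dries and Speissegger \cite{vdDS}.

\begin{thm}[Valette]\label{thm:Valette}
Let $f:\R^d\to[0,\infty)$ be definable. There are definable sets $W_1,\dots,W_q\subset\R^d$ and a finite definable partition of $\R^d$ such that, on each piece, either $f=0$ or
\begin{align}\label{eq:monomial}
f\asymp\prod_{k=1}^q\dist(\cdot,W_k)^{r_k},
\end{align}
with exponents $r_k\in K$ that depend on the piece.
\end{thm}

\begin{rem}\label{rem:Valette}
We use the theorem in the following form. \emph{Let $f\ge0$ be a definable function on a $d$-graph $\Gamma$. There are nonempty closed definable sets $W_1,\dots,W_q\subset\Gamma$ of dimension less than $d$ such that, on each component of $\Gamma\setminus\bigcup W_k$, either $f=0$ or \eqref{eq:monomial} holds.}

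Indeed, $\pi$ is bi-Lipschitz on $\Gamma$, so we may assume that $\Gamma=\R^d$. Replace each $W_k$ by the boundary of $\overline{W_k}$. Outside $\overline{W_k}$ this does not change the distance. Inside $\overline{W_k}$ the old distance vanishes, so it does not occur in \eqref{eq:monomial} where $f>0$. Then add to the list, with exponent zero, the boundaries of the pieces and of $f^{-1}(0)$, and discard the empty sets.
\end{rem}

\section{Elementary models of definable sets}\label{sec:models}

The following theorem is the general form of Theorem \ref{thm:subanalytic}.

\begin{thm}\label{thm:models}
Let $X_1,\dots,X_k\subset\R^n$ be definable and let $0<\eps<1$. There is an $\eps$-perturbation $h$ of $\R^n$ such that $h(X_1),\dots,h(X_k)$ are elementary.
\end{thm}

It is a consequence of the next statement, which says that a finite union of $d$-graphs can be made elementary as soon as enough sets of smaller dimension have been made elementary.

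\begin{thm}\label{thm:graphs}
Let $\Gamma_1,\dots,\Gamma_m$ be $d$-graphs in $\R^n$, let $Z_*\subset\R^n$ be a closed definable set of dimension less than $d$, and let $0<\eps<1$. There exist $\delta>0$ and a finite family $\cZ$ of closed definable sets of dimension less than $d$, with $Z_*\in\cZ$, that have the following property.

Suppose that $h_0$ is a $\delta$-perturbation that sends every member of $\cZ$ onto an elementary set. Then there is an $\eps$-perturbation $h$, equal to $h_0$ on every member of $\cZ$, such that $h(\Gamma_1),\dots,h(\Gamma_m)$ are elementary.
\end{thm}

Theorem \ref{thm:graphs} is proved in Section \ref{sec:proof}.

\begin{proof}[Proof of Theorem \ref{thm:models}]
We argue by induction on the dimension $d$ of $X=\bigcup X_i$. If $X$ is finite, we move its points to sufficiently close rational points, keep the origin fixed, and extend the displacement by McShane's formula.

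Let $d\ge1$, and let $\Gamma_1,\dots,\Gamma_m$ be given by Lemma \ref{lem:cover}. Choose a closed definable set $Z_*$ of dimension less than $d$ that contains $X\setminus\bigcup\Gamma_j$ and, for all $i$ and $j$, the boundary of $X_i\cap\Gamma_j$ in $\Gamma_j$. Then $X_i$ is the union of $X_i\cap Z_*$ and some components of the sets $\Gamma_j\setminus Z_*$.

Let $\delta$ and $\cZ$ be given by Theorem \ref{thm:graphs}. By the inductive assumption, there is a $\delta$-perturbation $h_0$ that sends the members of $\cZ$ and the sets $X_i\cap Z_*$ onto elementary sets. Let $h$ be the resulting $\eps$-perturbation. The sets $h(X_i\cap Z_*)$ are elementary. So are the sets $h(\Gamma_j)\setminus h(Z_*)$, and hence their components. Therefore each $h(X_i)$ is elementary.
\end{proof}

\begin{rem}
In general $h$ cannot be differentiable at the origin. Consider the subanalytic cone $X=\{(tu,te^u,t):0\le u\le1,\ t\ge0\}$. If a bi-Lipschitz map $h$ is differentiable at $0$, then the tangent cone of $h(X)$ is the image of $X$ by a linear isomorphism. This cone is not semialgebraic, and so neither is $h(X)$.
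\end{rem}

\subsection{Lipschitz maps}

\begin{cor}\label{cor:maps}
Let $f:\R^n\to\R^p$ be a definable Lipschitz map and let $0<\eps<1$. There are an $\eps$-perturbation $h$ of $\R^n$ and an elementary Lipschitz map $g:\R^n\to\R^p$ such that
\[
\Lip(g\circ h-f)\le\eps\qquad\text{and}\qquad|g\circ h-f|\le\eps|f| .
\]
\end{cor}

\begin{proof}
Let $H$ be a $\delta$-perturbation of $\R^{n+p}$ that sends the graph of $f$, the subspace $\R^n\times\{0\}$ and the point $(0,f(0))$ onto elementary sets. By Lemma \ref{lem:perturb} and \eqref{eq:tau}, for small $\delta$ we may write
\[
H(x,f(x))=(\tau_1(x),g_1(\tau_1(x))),\qquad H(x,0)=(\tau_0(x),g_0(\tau_0(x))),
\]
where $g_0$ and $g_1$ are elementary. The maps $\tau_1-\id$, $g_1\circ\tau_1-f$ and $g_0$ are $C\delta$-Lipschitz, with $C$ depending only on $\Lip f$. Subtracting the two formulas gives
\[
|\tau_1-\tau_0|\le\delta|f|,\qquad|g_1\circ\tau_1-g_0\circ\tau_0-f|\le\delta|f| .
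\]
Hence $g=g_1-g_0$ and $h=\tau_1$ satisfy both inequalities if $\delta$ is small. A translation by the elementary vector $\tau_1(0)$ ensures that $h(0)=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:subanalytic} and \ref{thm:comparison}}\label{sec:proofs}

Theorem \ref{thm:subanalytic} follows from Theorem \ref{thm:models} and Section \ref{ssec:subanalytic}.

Consider (1)$\Longrightarrow$(3) of Theorem \ref{thm:comparison}. If $\cS\subset\cS'$, we take $h=\id$. Otherwise the elementary sets associated with $\cS$ are definable in $\cS'$, and Theorem \ref{thm:models} applies. Since (3)$\Longrightarrow$(2) is trivial, it remains to show (2)$\Longrightarrow$(1).

Let $A$ be a cell definable in $\cS$, and let $(a,t)$ denote the points of $B=A\times[0,1)$. Let $f_0=0,f_1,\dots,f_p$, with $p\ge2$, be Lipschitz functions on $B$ that are definable in $\cS$. We assume that they vanish for $t=0$ and take pairwise distinct values at every point with $t>0$. Let $X$ be the union of their graphs. We identify $B$ with the graph of $f_0$.

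\begin{lem}\label{lem:book}
Let $g:X\to Y$ be a bi-Lipschitz homeomorphism onto a set definable in $\cS'$. Then $g(A\times\{0\})$ and $g(B)$ are definable in $\cS'$. Moreover, there are functions $\rho_0,\dots,\rho_p$ on $g(B)$, definable in $\cS'$, such that on $B$
\[
\rho_0\circ g\asymp t,\qquad\rho_i\circ g\asymp|f_i|\quad(1\le i\le p).
\]
\end{lem}

\begin{proof}
Let $e=\dim A$. The space $X$ is homeomorphic to the product of $\R^e$ and a star with $p+1$ half-open edges. Its local homology in degree $e+1$ has rank $p\ge2$ along $\Sigma=A\times\{0\}$, and rank $1$ elsewhere. The local homology of $Y$ is constant along each open simplex of a triangulation of $Y$ definable in $\cS'$. So $g(\Sigma)$ is a union of open simplices, and it is definable in $\cS'$. The components $Y_0,\dots,Y_p$ of $Y\setminus g(\Sigma)$ are then definable in $\cS'$ as well. They are the images of the graphs of $f_0,\dots,f_p$ over $\{t>0\}$.

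Put $\rho_0=\dist(\cdot,g(\Sigma))$ and $\rho_i=\dist(\cdot,Y_i)$ for $i\ge1$. The distance from $(a,t)\in B$ to $\Sigma$ is $t$. Its distance to the graph of $f_i$ is comparable to $|f_i(a,t)|$, because $f_i$ is Lipschitz. The lemma follows since $g$ is bi-Lipschitz.
\end{proof}

Assume (2). We first take for $A$ a point, with $p=2$ and $f_1=-f_2=f$, where $f$ is increasing. The function
\[
F(s)=\sup\{\rho_1(y):y\in g(B),\ \rho_0(y)\le s\}
\]
is definable in $\cS'$, and for some $C>0$ and all small $s>0$ it satisfies
\begin{align}\label{eq:F}
C^{-1}f(s/C)\le F(s)\le Cf(Cs).
\end{align}

Suppose that $\cS$ is polynomially bounded. Let $r>1$ be one of its exponents, and take $f(t)=t^r$. If $\cS'$ is polynomially bounded, then \eqref{eq:F} and Theorem \ref{thm:Miller} show that $r$ is an exponent of $\cS'$. If it is not, then $\cS'$ defines $\exp$ and hence all power functions. Every exponent of $\cS$ differs by an integer from one that exceeds $1$. Thus (1) holds.

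Suppose now that $\cS$ is not polynomially bounded, so that it defines $\exp$. Take $f(t)=e^{-1/t}$. By \eqref{eq:F}, the function $F$ is positive and tends to $0$ faster than every power. So $\cS'$ also defines $\exp$.

We show that $\cS\subset\cS'$. By cell decomposition, and after a semialgebraic change of coordinates, it suffices to show that every cell
\[
A\subset(2,3)\times(3,4)\times\dots\times(p+1,p+2),\qquad p\ge2,
\]
that is definable in $\cS$ is definable in $\cS'$. The functions $f_i(a,t)=t^{a_i}$ satisfy our assumptions, since their derivatives are bounded on the product of this box and $[0,1)$. By Lemma \ref{lem:book}, for every $a\in A$,
\[
a_i=\lim\frac{\log\rho_i(y)}{\log\rho_0(y)}\qquad\text{as } y\to g(a,0),\ y\in Y_0 .
\]
These limits define a map $g(A\times\{0\})\to\R^p$ that is definable in $\cS'$ and has image $A$. Hence $A$ is definable in $\cS'$. \qed

\subsection{Open questions}

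\begin{question}
Our construction may create corners at regular points. If $X$ is subanalytic, can $h$ be chosen so that it restricts to an analytic diffeomorphism between the regular parts of $X$ and $h(X)$?
\end{question}

\begin{question}
For a fixed compact subanalytic set $X$, how fast must the complexity of $h(X)$ grow as $\eps\to0$?
\end{question}

\section{Approximation and interpolation along a graph}\label{sec:interpolation}

We prove two lemmas. The first approximates a definable map, with small relative error, on a graph that has already been made elementary. It is important that its constant does not depend on $\eta$.

\begin{lem}\label{lem:approx}
Let $\Gamma$ be a $d$-graph and let $v:\Gamma\to\R^n$ be definable. There is a constant $C$ such that, for every $\eta>0$, there is a finite family $\cW$ of closed definable subsets of $\Gamma$ of dimension less than $d$ with the following property.

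Put $\Gamma^\circ=\Gamma\setminus\bigcup\cW$. Let $h$ be a $\delta$-perturbation, with $C\delta\le1$, that sends $\Gamma$ and the members of $\cW$ onto elementary sets. Then there is an elementary map $w:h(\Gamma^\circ)\to\R^n$ such that
\[
|w(h(a))-v(a)|\le C(\eta+\delta)\,|v(a)|\qquad\text{for all } a\in\Gamma^\circ .
\]
\end{lem}

\begin{proof}
Apply Remark \ref{rem:Valette} to $|v|$. On each component of $\Gamma\setminus\bigcup_{k=1}^qW_k$, either $v=0$ or
\[
v=\omega\prod_{k=1}^q\dist(\cdot,W_k)^{r_k},
\]
where $\omega$ is a definable map with $C_0^{-1}\le|\omega|\le C_0$. The sets $W_k$, the exponents and $C_0$ do not depend on $\eta$.

Given $\eta$, partition each component of the second kind into finitely many definable sets, on each of which $|\omega-c|\le\eta$ for some $c\in\Q^n$ with $|c|\le2C_0$. Let $W_0$ be the union of their boundaries in $\Gamma$, and let $\cW=\{W_0,\dots,W_q\}$.

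Let $V$ be a component of $\Gamma^\circ$. Then $h(V)$ is a component of the elementary set $h(\Gamma^\circ)$, so it is elementary. If $v=0$ on $V$, we put $w=0$ on $h(V)$. Otherwise we put
\[
w=c\prod_{k=1}^q\dist(\cdot,h(W_k))^{r_k}\qquad\text{on } h(V),
\]
with the vector $c$ and the exponents that correspond to $V$. This defines an elementary map. By \eqref{eq:bilip}, each ratio $\dist(h(a),h(W_k))/\dist(a,W_k)$ lies in $[1-\delta,1+\delta]$. For $\delta\le1/2$, the ratio of the two monomials therefore differs from $1$ by at most $C_1\delta$, where $C_1$ depends only on the exponents. Consequently
\[
|w(h(a))-v(a)|\le(\eta+2C_0C_1\delta)\,C_0\,|v(a)| .\qedhere
\]
\end{proof}

The second lemma replaces an almost flat graph by an elementary one. The displacement is small wherever we have an accurate elementary sample of the graph. The interpolation formula is McShane's.

\begin{lem}\label{lem:interpolation}
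Let $L$ and $\eta$ be positive rational numbers. Let $\Gamma$ be the $d$-graph of an $L$-Lipschitz map $\xi:P\to P^\perp$, and suppose that $\Gamma$ is $\eta$-flat off a nonempty closed elementary set $Z\subset\Gamma$. Let $E\subset\R^n\times[0,\infty)$ be an elementary set, possibly empty, such that
\[
\dist(y,\Gamma)\le t\qquad\text{for all }(y,t)\in E .
\]
Then there is a definable map $\psi:P\to P^\perp$ such that
\begin{enumerate}
\item $\xi+\psi$ is elementary;
\item $\psi=0$ on $\pi(Z)$, and $\Lip\psi\le2\sqrt n\,\eta$;
\item $|\psi(\pi(y))|\le2\sqrt n\,(1+L)\,t$ for all $(y,t)\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct each coordinate $\psi_\nu$ of $\psi$ separately. For $(y,t)\in E$ we have $|y_\nu-\xi_\nu(\pi(y))|\le(1+L)t$. Consider the elementary set
\[
G=\{(\pi(y),\,y_\nu+(1+L)t):(y,t)\in E\}\cup\{(\pi(z),z_\nu):z\in Z\}.
\]
Every $(u',s)\in G$ satisfies $s\ge\xi_\nu(u')$.

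Let $U$ be a component of $P\setminus\pi(Z)$, and let $\lambda$ be the $\nu$-th coordinate of $\lambda_U$. For $u\in\overline U$ put
\[
g_U(u)=\inf\{s+\lambda(u-u')+\eta|u-u'| : (u',s)\in G,\ u'\in\overline U\}.
\]
The infimum is over a nonempty set, because $\emptyset\ne\partial U\subset\pi(Z)$. Since $\xi_\nu-\lambda$ is $\eta$-Lipschitz on $\overline U$, we have $g_U\ge\xi_\nu$. The function $g_U$ is elementary, because $G$, $U$, $\lambda$ and $\eta$ are. The function $g_U-\lambda$ is an infimum of $\eta$-Lipschitz functions, so it is $\eta$-Lipschitz. Finally,
\begin{align}\label{eq:below}
g_U(u')\le s\qquad\text{if }(u',s)\in G\text{ and }u'\in\overline U .
\end{align}
In particular $g_U=\xi_\nu$ on $\partial U$.

Define $\psi_\nu=g_U-\xi_\nu$ on each $U$, and $\psi_\nu=0$ on $\pi(Z)$. Then (1) holds, because $Z$ and the finitely many functions $g_U$ are elementary. By \eqref{eq:below} we have $0\le\psi_\nu(\pi(y))\le2(1+L)t$ for $(y,t)\in E$, which gives (3).

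The function $\psi_\nu$ is nonnegative, is $2\eta$-Lipschitz on each $\overline U$, and vanishes on $\partial U$. If $u\in U$ and $u'\notin U$, then the segment $[u,u']$ meets $\partial U$, so $\psi_\nu(u)\le2\eta|u-u'|$. Hence, whenever $u$ and $u'$ do not lie in a common component, both $\psi_\nu(u)$ and $\psi_\nu(u')$ belong to $[0,2\eta|u-u'|]$. Thus $\psi_\nu$ is $2\eta$-Lipschitz on $P$, which gives (2).
\end{proof}

\section{Proof of Theorem \ref{thm:graphs}}\label{sec:proof}

Let $\pi_j$ and $\sigma_j$ be the projection and the retraction associated with $\Gamma_j$. For $i<j$ put
\[
v_{ij}:\Gamma_i\to\R^n,\qquad v_{ij}(a)=\sigma_j(a)-a .
\]
The construction depends on a small number $\eta>0$, and we take $\delta=\eta$. In this section $C$ denotes constants that depend only on $\Gamma_1,\dots,\Gamma_m$. They may change from line to line, but they never depend on $\eta$ or on $h_0$.

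We first choose the family $\cZ$. For $i<j$, let $\cW_{ij}$ be the family given by Lemma \ref{lem:approx} for $\Gamma_i$, $v_{ij}$ and $\eta$. Let $\Gamma_{ij}^\circ$ be the complement of its union in $\Gamma_i$. It is dense in $\Gamma_i$.

Put $Z_{m+1}=Z_*\cup\{0\}$. For $j=m,m-1,\dots,1$, in this order, use Lemma \ref{lem:flat} to choose a closed definable set $Z_j\subset\Gamma_j$ of dimension less than $d$ such that
\begin{enumerate}
\item[(a)] $\Gamma_j$ is $\eta$-flat off $Z_j$;
\item[(b)] $Z_j$ contains the members of $\cW_{jl}$ for $j<l\le m$;
\item[(c)] $Z_j$ contains $\sigma_j(Z_l)$ for $j<l\le m+1$.
\end{enumerate}
By (c), $Z_j$ is nonempty. Let $\cZ$ consist of $Z_*$, the sets $Z_1,\dots,Z_{m+1}$, and the members of all the families $\cW_{ij}$. Put
\[
A_j=Z_1\cup\dots\cup Z_{m+1}\cup\Gamma_1\cup\dots\cup\Gamma_j,\qquad0\le j\le m .
\]
Thus $A_0$ is the union of the members of $\cZ$.

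For $x\in\Gamma_j$ and $z\in\R^n$ we have
\begin{align}\label{eq:retraction}
|x-\sigma_j(z)|=|\sigma_j(x)-\sigma_j(z)|\le C|x-z| .
\end{align}
Since $Z_l\subset\Gamma_l$ for $l<j$, it follows from (c) and \eqref{eq:retraction} that
\begin{align}\label{eq:distance}
\dist(x,\,Z_j\cup\Gamma_1\cup\dots\cup\Gamma_{j-1})\le C\dist(x,A_{j-1})\qquad\text{for }x\in\Gamma_j .
\end{align}

Now let $h_0$ be an $\eta$-perturbation that sends the members of $\cZ$ onto elementary sets. We construct $C\eta$-perturbations $h_1,\dots,h_m$ such that
\begin{align}\label{eq:induction}
h_j=h_{j-1}\text{ on }A_{j-1}\qquad\text{and}\qquad h_j(\Gamma_j)\text{ is elementary}.
\end{align}
This suffices. Indeed, the number $m$ of steps does not depend on $\eta$, so for small $\eta$ the map $h_m$ is an $\eps$-perturbation. It equals $h_0$ on $A_0$, and $h_m(\Gamma_j)=h_j(\Gamma_j)$ for every $j$.

Suppose that $h=h_{j-1}$ has been constructed. It sends $\Gamma_1,\dots,\Gamma_{j-1}$ and the members of $\cZ$ onto elementary sets. By Lemma \ref{lem:perturb}, $h(\Gamma_j)$ is the graph of a $C$-Lipschitz map $\tilde\xi$, and it is $C\eta$-flat off the elementary set $h(Z_j)$.

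We next produce samples of $h(\Gamma_j)$. For each $i<j$, Lemma \ref{lem:approx} gives an elementary map $w_i$ on $h(\Gamma_{ij}^\circ)$ with
\begin{align}\label{eq:w}
|w_i(h(a))-v_{ij}(a)|\le C\eta\,|v_{ij}(a)|\qquad\text{for }a\in\Gamma_{ij}^\circ .
\end{align}
For small $\eta$, this implies $\frac12|v_{ij}(a)|\le|w_i(h(a))|\le2|v_{ij}(a)|$. Since $\Lip(h-\id)\le C\eta$, we also have
\[
|h(\sigma_j(a))-h(a)-v_{ij}(a)|\le C\eta\,|v_{ij}(a)| .
\]
Together with \eqref{eq:w}, this shows that the point $y_i(a)=h(a)+w_i(h(a))$ satisfies
\begin{align}\label{eq:sample}
|y_i(a)-h(\sigma_j(a))|\le\theta\,|w_i(h(a))|
\end{align}
for a rational constant $\theta\le C\eta$. The set
\[
E=\bigcup_{i<j}\bigl\{\bigl(b+w_i(b),\ \theta|w_i(b)|\bigr):b\in h(\Gamma_{ij}^\circ)\bigr\}
\]
is elementary. By \eqref{eq:sample}, it satisfies the assumption of Lemma \ref{lem:interpolation} for the graph $h(\Gamma_j)$. We apply that lemma, after increasing the Lipschitz and flatness constants to rational values. Let $\psi$ be the resulting map, and define
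\[
\chi(x)=\psi(\pi_j(h(x)))\qquad\text{for }x\in\Gamma_j .
\]
The map $\chi$ is $C\eta$-Lipschitz and vanishes on $Z_j$. We claim that
\begin{align}\label{eq:key}
|\chi(x)|\le C\eta\,\dist(x,A_{j-1})\qquad\text{for }x\in\Gamma_j .
\end{align}

Let $i<j$ and $a\in\Gamma_{ij}^\circ$. By parts (2) and (3) of Lemma \ref{lem:interpolation} and by \eqref{eq:sample},
\[
|\chi(\sigma_j(a))|\le|\psi(\pi_j(y_i(a)))|+C\eta\,|y_i(a)-h(\sigma_j(a))|\le C\eta\,|v_{ij}(a)| .
\]
For $x\in\Gamma_j$, inequality \eqref{eq:retraction} gives $|x-\sigma_j(a)|\le C|x-a|$, and hence $|v_{ij}(a)|\le C|x-a|$. Therefore
\[
|\chi(x)|\le|\chi(\sigma_j(a))|+C\eta\,|x-\sigma_j(a)|\le C\eta\,|x-a| .
\]
As $\Gamma_{ij}^\circ$ is dense in $\Gamma_i$, we obtain $|\chi(x)|\le C\eta\dist(x,\Gamma_i)$. We also have $|\chi(x)|\le C\eta\dist(x,Z_j)$, because $\chi$ vanishes on $Z_j$. Now \eqref{eq:key} follows from \eqref{eq:distance}.

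By \eqref{eq:key}, the map equal to $\chi$ on $\Gamma_j$ and to $0$ on $A_{j-1}$ is well defined and $C\eta$-Lipschitz. Extend it by McShane's formula to a definable $C\eta$-Lipschitz map $\chi:\R^n\to\R^n$, and put $h_j=h+\chi$. Then $h_j=h$ on $A_{j-1}$, which contains the origin, so $h_j$ is a $C\eta$-perturbation. For $x\in\Gamma_j$ we have $h_j(x)=h(x)+\psi(\pi_j(h(x)))$. Hence $h_j(\Gamma_j)$ is the graph of $\tilde\xi+\psi$, which is elementary. This establishes \eqref{eq:induction} and proves the theorem. \qed

\end{document}
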